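# Upward Book Embeddings of Planar st-Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** A $k$-page upward book embedding ($k$UBE) of an acyclic digraph arranges the vertices in a topological order and distributes the edges among $k$ crossing-free pages. Binucci et al. proved that deciding whether an $st$-graph has a $k$UBE is NP-complete for $k\ge 3$, and asked whether this remains true for upward planar digraphs when $k=3$. We prove NP-completeness for planar $st$-graphs and every $k\ge 3$. For this class hardness was known only for $k=2$. Along the way we construct $n$-vertex planar $st$-graphs that need $\Omega(\log^{1/3} n)$ pages. The page number of upward planar digraphs is therefore unbounded; the previous lower bound was five.

## 1 Introduction

A *$k$-page upward book embedding* ($k$UBE) of an acyclic digraph consists of a topological order of the vertices along a line, the *spine*, and an assignment of the edges to $k$ *pages* such that no two edges of a page have alternating endpoints. The least such $k$ is the *page number*. For fixed $k$, the problem $k$UBE Testing asks whether a given digraph has a $k$UBE. An *$st$-graph* is an acyclic digraph with one source and one sink. A digraph is *upward planar* if it has a planar drawing in which every edge points upward, and a *planar $st$-graph* is an upward planar $st$-graph.

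**Complexity of testing.** Heath and Pemmaraju [9] gave a linear-time algorithm for $k=1$ and proved NP-completeness for $k=6$. Binucci et al. [3] proved NP-completeness for every $k\ge3$, even for $st$-graphs. Their instances are not upward planar, and they left open the complexity for upward planar digraphs and three pages. Bekos et al. [1] later showed that the case $k=2$ is NP-complete for planar $st$-graphs. Parameterized versions are studied in [2], and the version with a prescribed page assignment in [5].

**Page number of upward planar digraphs.** Nowakowski and Parker [13] asked in 1989 whether planar posets have bounded page number. The same question for all upward planar digraphs has become a central one in the area [3, 5, 8, 10]. Jungeblut, Merker, and Ueckerdt proved a lower bound of $5$ and an upper bound of $O(n^{2/3}\log^{2/3}n)$ [10], as well as a constant bound for outerplanar acyclic digraphs [11]. The two questions are linked: if $k$ pages sufficed for all planar $st$-graphs, then $k$UBE Testing would be trivial on them.

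**Contribution.** We settle both questions for planar $st$-graphs.

- There are $n$-vertex planar $st$-graphs with page number $\Omega(\log^{1/3}n)$ (Theorem 1, Section 3).
- For every $k\ge3$, $k$UBE Testing is NP-complete for planar $st$-graphs (Theorem 3, Section 5). This strengthens the hardness theorem of [3], answers the question asked there, and with [1, 9] determines the complexity on this class for every $k$.

The first result leads to the second through a gadget that forces two edges into the same page (Section 4). We extract it from the point at which an attempt to embed the graphs of Section 3 must fail.

Several ingredients have precedents. Triangles spread over three parts of the spine are used for lower bounds in [10] and [7]. The ladders in Lemma 5 are the fences of [10]. Clause vertices that may be placed in one of several ports come from the reduction in [1]. Deriving a gadget from a critical counterexample follows the signal senders of Ramsey theory [4].

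## 2 Preliminaries

We write $u\prec v$ if there is a nontrivial directed path from $u$ to $v$, and $u<v$ if $u$ precedes $v$ on the spine. An edge $(a,b)$ *passes over* $v$ if $a<v<b$. Two edges *conflict* if their endpoints are distinct and alternate on the spine.

Every planar $st$-graph comes with an upward planar embedding. The incoming edges of each vertex, and the outgoing ones, are ordered from left to right. Each face is bounded by a *left path* and a *right path* with a common source and sink. See [6] for these standard facts.

Given a partition of the spine into three intervals, a triangle is *split* if it has a vertex in each of them.

**Property 1.** A $k$UBE has at most $k^3$ vertex-disjoint split triangles with respect to any such partition.

*Proof.* Compare two disjoint split triangles in each interval. Two of the three comparisons agree, and the edges joining those two intervals conflict. So no two of the triangles use the same triple of pages. ∎

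**Schemes.** A *scheme* is an acyclic digraph whose edges are labeled *hard* or *soft*. A *layout* is a topological order together with a conflict-free assignment of the hard edges to $k$ pages. Soft edges only constrain the order. A vertex *misses* a page if none of its hard edges lies in that page. A layout is *frugal* if every vertex misses some page.

A *subdivision* of a scheme is a digraph obtained by subdividing soft edges any number of times. A scheme is *realizable* if some subdivision has a $k$UBE. Such a $k$UBE induces a layout. The next lemma gives a partial converse.

**Lemma 1.** Let $k\ge3$, and consider a layout of an $n$-vertex scheme. Suppose that each vertex $v$ passed over by a soft edge misses a page $\mu(v)$. If every soft edge is subdivided at least $2n$ times, then the layout extends to a $k$UBE in which all new edges passing over $v$ lie in page $\mu(v)$.

*Proof.* Choose $\mu$ arbitrarily at the other vertices, and number the soft edges. Between consecutive vertices $v<v'$ insert two blocks, each with one subdivision vertex for every soft edge spanning this gap. The first block is in increasing order and the second in decreasing order.

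The new edges passing over $v$ are nested, and the only hard edges they conflict with are incident to $v$. Put them in page $\mu(v)$. The edges between the two blocks are also nested; put them in a page $\gamma\notin\{\mu(v),\mu(v')\}$. Put the edges from $v$ to the first block in a page other than $\mu(v)$ and $\gamma$. Put those from the second block to $v'$ in a page other than $\mu(v')$ and $\gamma$. No page contains a conflict. Surplus subdivision vertices are accommodated by replacing one subdivision vertex with a path that is consecutive on the spine. ∎

## 3 A Lower Bound on the Page Number

We build the digraphs from left to right, repeatedly extending the right boundary.

**Rounds.** Let $P=(p_i)$ be a subpath of the right boundary, indexed by consecutive integers. A *round* with *period* $L\ge6$ and *offset* $o$ uses the set $D$ of indices of $P$ congruent to $o$ modulo $L$. For any two consecutive elements $d$ and $d'=d+L$ of $D$ it adds, on the right and in this order:

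1. the *chords* $(p_{d+1},p_i)$ for $i=d+3,\dots,d'-1$, of which the last is the *long chord*;
2. the *detour* $p_{d+1},p'_{d+1},p'_{d+2},\dots,p'_{d'-1},p_{d'-1}$, whose inner vertices are new;
3. the *chords* $(p_d,p'_{d+1})$ and $(p'_{d'-1},p_{d'})$.

We call $p_{d+1}$ a *start vertex* and $p_{d'-1}$ an *end vertex*. Set $p'_d=p_d$ for $d\in D$. The next round is applied to the path $(p'_i)$ with $\min D\le i\le\max D$. The *index* of $p_i$ and of $p'_i$ is $i$.

**The digraphs $G_h$.** Let $S_j=6\cdot27^j$. The sequence $W_0$ is a single round with period $6$ and offset $3$, and
$$W_{j+1}=W_j,\ R_j,\ W_j,\ R'_j,\ W_j,$$
where the rounds $R_j$ and $R'_j$ have period $12S_j$ and offsets $0$ and $6S_j$, respectively. The periods in $W_j$ add up to $S_j$.

The planar $st$-graph $G_h$ is obtained by applying $W_h$ to a path $P_0$ with indices $-3S_h,\dots,3S_h$. Let $P_r$ be the path produced by the $r$-th round. Every $P_r$ contains the indices in $[-2S_h,2S_h]$. There are $2\cdot3^h-1$ rounds, so $G_h$ has $O(81^h)$ vertices.

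**Property 2.** The digraph $G_h$ satisfies the following conditions.

- **R1** Every inner face either is a triangle whose right path is a chord, or has a long chord as its left path and a detour as its right path.
- **R2** A vertex lies on at most two of the paths $P_r$, and these are consecutive.
- **R3** All in-degrees are at most $3$, and the source has degree $1$. Start vertices have in-degree $1$, and end vertices have out-degree $1$. The last inner vertex of a detour has in-degree at most $2$.
- **R4** Let $P,P'$ be input or output paths of rounds in the same copy of $W_j$. If $i,i+S_j\in[-2S_h,2S_h]$, then the vertex of index $i$ on $P$ reaches the vertex of index $i+S_j$ on $P'$.

*Proof.* R1 holds by construction. Of two consecutive rounds, one has $D\subseteq 3+6\mathbb Z$ and the other has $D\subseteq6\mathbb Z$. This gives R2. It also shows that the vertices $p_d,p_{d+1},p_{d'-1},p_{d'}$ have degree $2$ when their round begins. Moreover, an endpoint of a chord of step 3 later gains at most one edge, namely an incoming chord of step 1 in the next round. This gives R3. Finally, R4 holds because the input and output paths of a round of period $L$ share every $L$-th vertex. ∎

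**Open edges.** Fix a $k$UBE of $G_h$, and let $\tau$ be the vertex of index $0$ on $P_0$. An edge $(a,b)$ is *open* if $a\le\tau<b$. At every stage of the construction the right boundary has exactly one open edge. We thus obtain a left-to-right list of open edges in which consecutive edges lie on the left and the right path of a common face.

The open edges of a round, from its input path to its output path, have their indices in one interval $[d,d']$. The intervals of consecutive rounds overlap. Hence a copy $X$ of $W_j$ determines a contiguous sublist whose indices lie in an interval $I(X)$ of length at most $S_j$. In particular, all these intervals lie in $[-S_h,S_h]$.

For a vertex $\tau'>\tau$, call an open edge *early* if its head is at most $\tau'$. Let $\alpha(X)$ be the maximum, over $\tau'$, of the number of maximal runs of early edges in the sublist of $X$. For $\tau''\le\tau$, call an open edge *late* if its tail is at least $\tau''$, and define $\beta(X)$ in the same way from runs of late edges.

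**Lemma 2.** Every copy $Z$ of $W_j$ satisfies $\alpha(Z)+\beta(Z)\ge j+2$.

*Proof.* We use induction on $j$; the case $j=0$ is clear. Let $Z$ be a copy of $W_{j+1}$, let $Y$ be its middle copy of $W_j$, and put $S=S_j$.

Every integer has distance at least $3S$ from $12S\mathbb Z$ or from $6S+12S\mathbb Z$. So for one of the two rounds adjacent to $Y$ we have $I(Y)\subseteq[d+2S,d'-2S]$, where $d,d'$ are consecutive elements of its set $D$. The long chord $e=(p_{d+1},p_{d'-1})$ of this round is open, because the open edge of the adjacent path of $Y$ lies on a directed path between the endpoints of $e$.

Let $X$ be the copy of $W_j$ on the other side of this round. The interval $I(X)$ meets $[d,d']$, so it lies entirely below $d'-2S$ or entirely above $d+2S$. By R4, in the first case the head of $e$ comes after the heads of all open edges of $X$ and $Y$. In the second case the tail of $e$ comes before all their tails.

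Consider the first case. Choose heads $\tau_X$ and $\tau_Y$ of open edges of $X$ and $Y$ that attain $\alpha(X)$ and $\alpha(Y)$, and let $\tau'$ be the later one. For this threshold, one of $X,Y$ has its maximum number of runs and the other has at least one early edge. The edge $e$ lies between them in the list and is not early. Therefore
$$\alpha(Z)\ge\min\{\alpha(X),\alpha(Y)\}+1.$$
Also, $\alpha$ and $\beta$ are at least as large on $Z$ as on $X$ and on $Y$. Let $U\in\{X,Y\}$ have the smaller value of $\alpha$. Then $\alpha(Z)+\beta(Z)\ge\alpha(U)+1+\beta(U)\ge j+3$. The second case is the same with heads and tails exchanged. ∎

**Theorem 1.** If $h>12k^3$, then $G_h$ has no $k$UBE. Consequently, there are $n$-vertex planar $st$-graphs with page number $\Omega(\log^{1/3}n)$.

*Proof.* Suppose that $G_h$ has a $k$UBE, and write $\alpha=\alpha(W_h)$ and $\beta=\beta(W_h)$. Let $\tau'$ attain $\alpha$, and cut the spine just after $\tau$ and just after $\tau'$.

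In at least $\alpha-1$ faces the left open edge is early and the right one is not. Such a face is not bounded by a detour, since there the right head is no later than the left head. By R1 it is a triangle $a\prec b\prec c$ with right path $(a,c)$. The two heads differ, so the left open edge is $(a,b)$. Hence $a\le\tau<b\le\tau'<c$, and the triangle is split.

A round contains at most two of these triangles, one from step 1 and one from step 3. By R2, rounds whose numbers differ by at least three have no common vertex. So at least $(\alpha-1)/6$ of the triangles are disjoint, and Property 1 gives $\alpha\le6k^3+1$.

Similarly, a late edge can be followed by an edge that is not late only in a triangle with left open edge $(b,c)$ and $a<\tau''\le b\le\tau<c$. The same count gives $\beta\le6k^3+1$. By Lemma 2, $h\le12k^3$. ∎

## 4 Existence of Equality Gadgets

A *$k$-gadget* is a planar $st$-graph with a vertex $v$ on its right boundary such that:

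- **E1** in every $k$UBE, the edges passing over $v$ occupy at least $k-1$ pages;
- **E2** in some $k$UBE, they occupy exactly $k-1$ pages.

Suppose that a $k$-gadget is part of a larger digraph. Consider an edge that enters $v$ from before the source of the gadget, or leaves $v$ for a vertex after its sink. It conflicts with every gadget edge passing over $v$. By E1, all such edges lie in the same page.

**Lemma 3.** There is a $3$-gadget.

*Proof.* Take a path $a_1,\dots,a_5$. Add $(a_1,a_3)$ and $(a_3,a_5)$ on its left, $(a_2,a_4)$ on its right, and a path $a_2,v,a_4$ further right. The edge $(a_2,a_4)$ passes over $v$, and so does one of the edges $(a_1,a_3)$, $(a_3,a_5)$, both of which conflict with it. This gives E1. For E2, use the order $a_1,a_2,v,a_3,a_4,a_5$. Put the three edges among $a_2,v,a_4$ in one page and all other edges in a second page. ∎

**Forks.** A *fork* is a scheme with exactly two sinks that becomes a planar $st$-graph when both are joined to a new sink. A fork is *biased* if it has a frugal layout and the same sink is last in all its layouts, frugal or not.

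**Lemma 4.** For every $k\ge4$ there is a biased fork.

*Proof.* Assume that there is none. Let $G=G_h$ with $h>12k^3$, and declare all its edges hard. We construct a $k$UBE of $G$, contradicting Theorem 1.

*Prefixes.* Order the edges of $G$ by a depth-first search from the source. The search takes outgoing edges from left to right, and it continues from a vertex only after traversing all its incoming edges. A *prefix* is the subgraph formed by an initial segment of this order. It has one source, and its sinks lie on the outer face in a left-to-right order.

Let $H$ be a prefix and let $e=(u,v)$ be the next edge. Then $u$ lies on the right boundary of $H$, and $v$ is the rightmost sink of $H+e$. If $u$ is a sink of $H$, it is the rightmost one. If $v\in H$, then $e$ completes the face on its left, and $v$ is the rightmost sink of $H$ other than $u$.

We show by induction that every prefix has a frugal layout in which the sinks appear from left to right. This is trivial for one edge. Assume it for $H$.

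If $u$ is a sink of $H$ and $v\notin H$, then $u$ is last on the spine. We append $v$ and put $e$ in a page that keeps $u$ missing a page. We exclude this case from now on.

If $u$ is a sink of $H$ and $v\in H$, then $e$ is leftmost at its tail but not at its head. So $e$ is the last edge of a detour, and $u$ has in-degree at most $2$ by R3.

*Guards.* Let $w$ be a vertex of $H$ with leftmost incoming edge $(a,w)$ and leftmost outgoing edge $(w,b)$. A *left guard* of $w$ is a new hard edge $(w^-,w^+)$, drawn in the angle between these two edges, together with the soft path $a,w^-,w,w^+,b$. Right guards are symmetric. If guards of $w$ and of $b$ both run along the same side of $(w,b)$, we replace the soft edges $(w^+,b)$ and $(w,b^-)$ by the single soft edge $(w^+,b^-)$. This preserves planarity and all the order constraints.

Form a scheme $K$ from $H$ as follows. Give both guards to every vertex that is neither the source nor a sink, except that $u$ gets no right guard. Join the sinks other than $u$ by a soft path from left to right, and let $x$ be its last vertex. Note that $x=v$ if $v\in H$.

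The layout of $H$ extends to a layout of $K$: nest the guards of $w$ immediately around $w$, in a page that $w$ misses.

*Every layout of $K$ is frugal.* A vertex without guards has at most three hard edges, and $k\ge4$. For a guarded vertex $w$ we find a guard that conflicts with all hard edges at $w$. Then $w$ misses the page of that guard.

Whenever $H$ contains a chord, it contains the triangle to its left. Hence every in-neighbor of $w$ equals or reaches the leftmost one, except possibly the rightmost in-neighbor of an end vertex. Likewise, every out-neighbor equals or is reached from the leftmost one, except possibly along the first edge of a detour. There are three cases.

- If neither exception occurs at $w$, the left guard works. This includes $w=u$. Indeed, $u$ has an outgoing edge in $H$ and still lacks another, so it is not an end vertex and $H$ contains no detour edge leaving it as a start vertex.
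- If $w$ is a start vertex, it has in-degree $1$, and the guard with the earlier head works.
- If $w$ is an end vertex, it has out-degree $1$, and the guard with the later tail works.

*Adding $e$.* If $u$ is a sink, then $K$ is a fork with sinks $x$ and $u$. It is not biased, so it has a layout with $x$ last. Take this layout and add the soft edge $(u,x)$ to $K$. In all cases $K$ now has the single sink $x$ and a frugal layout.

Attach a new sink $v^*$ on the right by a hard edge $(u,v^*)$. The result is a fork, and placing $v^*$ immediately after $u$ gives it a frugal layout. It is not biased, so it has a layout in which $v^*$ is last and hence $x$ is second to last.

If $v\notin H$, rename $v^*$ as $v$. Otherwise, replace $(u,v^*)$ by $(u,x)=e$ in the same page. Any edge conflicting with $(u,x)$ also conflicted with $(u,v^*)$, so no page acquires a conflict.

We obtain a layout of $H+e$ with the sinks in the required order. Only $u$ and $v$ have gained an edge. The vertex $v$ has at most three edges, and so does $u$ if it was a sink. Otherwise the left guard of $u$ also conflicts with $e$, because its head precedes $x$. So the layout is frugal, which completes the induction. ∎

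**Lemma 5.** If $k\ge3$ and there is a biased fork, then there is a $k$-gadget.

*Proof.* Let $K$ be a biased fork with left sink $x$ and right sink $y$. After a reflection we may assume that $x$ is always last. Let $z$ be the source of the face created by joining $x$ and $y$ to a new sink. All additions below are drawn in this region.

For $r\ge1$ define the scheme $F_r$ by adding to $K$:

- the hard edges $(w_1,v_1),\dots,(w_r,v_r)$, from left to right, on new vertices;
- the soft paths $z,w_1,\dots,w_r,y$ and $x,v_1,\dots,v_r$;
- the soft edge $(y,v_r)$.

*Step 1: we may assume that $F_1$ is realizable and that $y<x$ in every $k$UBE of every subdivision of $K$.*

Let $K_0=K$ and $y_0=y$. Obtain the fork $K_{i+1}$ from $K_i$ by adding a hard edge $(w,y_{i+1})$ on two new vertices and the soft path $z,w,y_i,y_{i+1}$.

Some $K_i$ has a frugal layout with $y_i$ last. To see this, start from a frugal layout of $K$. We can always place $w$ and $y_{i+1}$ immediately around $y_i$, using any page that $y_i$ misses. After two such steps the current right sink can be made to miss any prescribed page. We prescribe a page missed by the next vertex on the spine, and a third step then passes over both vertices. Repeating this, we eventually pass $x$.

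By Lemma 1, there is a smallest $j$ such that some subdivision of $K_j$ has a $k$UBE with $y_j>x$. We have $j\ge1$, and $y_{j-1}<x$ in every $k$UBE of every subdivision of $K_{j-1}$. In the $k$UBE for $K_j$, the only vertices between $x$ and $y_j$ therefore subdivide $(y_{j-1},y_j)$. They have degree $2$, so Lemma 1, with all existing edges regarded as hard, lets us add the soft edge $(x,y_j)$. The resulting scheme is $F_1$ for the fork $K_{j-1}$. We replace $K$ by $K_{j-1}$ and $y$ by $y_{j-1}$.

*Step 2: the construction.* In a $k$UBE of a subdivision of $F_r$ we have
$$w_1<\dots<w_r<y<x<v_1<\dots<v_r,$$
so $r\le k$. Fix the largest $r$ for which $F_r$ is realizable, and write $w=w_r$ and $a=v_r$. Modify $F_r$ into a scheme $F$ as follows.

- Replace the soft edge $(w,y)$ by a soft path $w,w',y$.
- Replace the soft edge $(y,a)$ by a soft edge $(y,b)$ to a new vertex $b$.
- Add hard edges $(w',c_1)$ and $(w',b)$, in this order to the right of $(w,a)$.
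- Add hard edges $(c_1,d_1),\dots,(c_{k-1},d_{k-1})$ from left to right.
- Add the soft paths $c_1,\dots,c_{k-1},b,d_{k-1}$ and $a,v,d_1,\dots,d_{k-1}$, where $v$ is new.

Then $F$ is a planar $st$-graph with $v$ on its left boundary.

*Step 3: every subdivision of $F$ satisfies E1.* Suppose that $a<b$ in some $k$UBE. Delete $v$, the $c_i$ and $d_i$, and the subdivided soft edges at these vertices. What remains is a subdivision of $F_{r+1}$ without its soft edge $(v_r,v_{r+1})$, where $w_{r+1}=w'$ and $v_{r+1}=b$. All vertices between $a$ and $b$ come after $x$, so they subdivide $(y,b)$. Lemma 1 supplies the missing soft edge, contradicting the choice of $r$.

Hence $b<a$, and
$$c_1<\dots<c_{k-1}<b<a<v<d_1<\dots<d_{k-1}.$$
The $k-1$ edges $(c_i,d_i)$ pairwise conflict and pass over $v$.

*Step 4: some subdivision of $F$ satisfies E2.* Take a $k$UBE of a subdivision of $F_r$, with $(w,a)$ in page $k$. Insert $w'$ immediately after $w$, and let the path from $w$ to $y$ pass through it.

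The last vertex $a$ has two incoming edges besides $(w,a)$, and both start after $w'$. Let them end instead at two new subdivision vertices, placed just before $a$ so that the two edges are nested. After these two vertices, end the spine with
$$c_1,\dots,c_{k-1},\,b,\,a,\,v,\,d_1,\dots,d_{k-1}.$$
Put $(w',c_1)$ and $(w',b)$ in page $k$, where they run parallel to $(w,a)$. Put $(c_i,d_i)$ in page $i$. No page contains a conflict.

The soft edges not yet embedded pass only over vertices of this final stretch, each of which has at most two embedded edges. Apply Lemma 1 with $\mu(v)\ne k$. Then no edge of page $k$ passes over $v$. The reflection of this subdivision is a $k$-gadget. ∎

Lemmas 3, 4, and 5 give the following.

**Theorem 2.** For every $k\ge3$ there is a $k$-gadget.

## 5 NP-Completeness for $k$UBE ($k\ge3$)

We first use the gadgets to block $k-2$ pages, and then show that the remaining two-page problem is NP-hard.

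**Axial schemes.** A scheme is *axial* if it is a planar $st$-graph with a soft path $z_0,\dots,z_m$ from the source to the sink, the *axis*, such that:

- no hard edge has an endpoint on the axis;
- for every hard edge $(u,u')$ there is an $\ell$ with $u\prec z_\ell\prec u'$.

**Lemma 6.** Fix $k\ge3$. From an axial scheme $J$ one can construct in polynomial time a planar $st$-graph that has a $k$UBE if and only if $J$ has a layout with two pages.

*Proof.* We replace the axis by an array with rows $i=1,\dots,T$, where $T=(m+1)(2k+1)$, and columns $j=0,\dots,k-1$.

For $1\le j\le k-2$, position $(i,j)$ holds a copy of a fixed $k$-gadget with hard edges, source $s_{ij}$, sink $t_{ij}$, and special vertex $v_{ij}$. For $j\in\{0,k-1\}$ it holds a single vertex $s_{ij}=v_{ij}=t_{ij}$. All symbols $v_{T+1,j}$ denote one new sink. We add:

- the *column edges* $(v_{ij},v_{i+1,j})$, which are hard for $1\le j\le k-2$ and soft otherwise;
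- the soft edges $(v_{i,j-1},s_{ij})$ and $(t_{ij},v_{i+1,j-1})$ for $j\ge1$.

The array is a planar $st$-graph, with each gadget to the left of its column. We have $v_{ij}\prec v_{i,j+1}\prec v_{i+1,j}$ for $i\le T$. Thus every $v_{ij}$ reaches every $v_{i'j'}$ with $i'\ge i+k$.

Divide the rows into $m+1$ *zones* of $2k+1$ consecutive rows, one for each $z_\ell$. The edges of $J$ that enter $z_\ell$ from outside the axis now enter the first row of its zone, and those that leave $z_\ell$ now leave the last row. Edges on the left of the axis attach to column $0$, and edges on the right to column $k-1$. Call the resulting scheme $J'$. The output is obtained by subdividing each soft edge $6(|V(J')|+|E(J')|)$ times. It is a planar $st$-graph of polynomial size.

Suppose that the output has a $k$UBE, and consider the columns $1,\dots,k-2$. Since $v_{i-1,j}\prec s_{ij}$ and $t_{ij}\prec v_{i+1,j}$, condition E1 forces all edges of a column into one page. For $j\ne j'$ we have
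$$v_{1,j}<v_{k+1,j'}<v_{2k+1,j}<v_{3k+1,j'},$$
so these two columns contain conflicting edges. The $k-2$ columns therefore occupy distinct pages.

Let $(u,u')$ be a hard edge of $J$ with $u\prec z_\ell\prec u'$. Every column has a vertex before $u$, in the middle row of the first zone. It also has one between $u$ and $u'$, in the middle row of the zone of $z_\ell$. So the column edge passing over $u$ conflicts with $(u,u')$. All hard edges of $J$ thus lie in the two remaining pages. Placing each $z_\ell$ at a column vertex in the middle row of its zone gives a two-page layout of $J$.

Conversely, take a layout of $J$ in pages $1$ and $2$. Replace each $z_\ell$ by its zone, row by row and from left to right within a row. Put hard column $j$ in page $j+2$. Lay out each gadget of column $j$ consecutively as in E2, permuting its pages so that no gadget edge of page $j+2$ passes over $v_{ij}$.

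For every soft edge entering or leaving this gadget, place one subdivision vertex just before or just after the gadget. Put the short edges so created in page $j+2$, nested inside those at $v_{ij}$. No page contains a conflict.

Now contract each gadget to one vertex and regard the short edges as hard. Every vertex except the sink uses at most two pages, so Lemma 1 embeds the remaining soft edges. Expanding the gadgets again creates no conflicts, since each new edge passes over all or none of a gadget. ∎

**Slots and items.** The problem Slot Assignment is as follows. We are given *slots* $1,\dots,n$ and two families of *items*, left and right. Each item is a set of two or three slots, and the following hold on each side.

- Two disjoint items do not interleave. That is, there are no $a<b<c<d$ with $a,c$ in one and $b,d$ in the other.
- An item meets at most one other item. Two items that meet have the form $\{i-1,i\}$ and $\{i,i+1\}$; we call the second one *reversed*.

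The question is whether each slot can be assigned to a side so that every item contains a slot assigned to its own side.

**Lemma 7.** Slot Assignment is NP-hard.

*Proof.* Satisfiability is NP-complete for formulas with at most three literals per clause and a planar variable–clause incidence graph [12]. Propagate unit clauses and eliminate pure literals. Then replace every variable by a cycle of implications between copies, one for each occurrence, in the order of the embedding. The formula stays planar, and every clause has two or three variables. Every variable now occurs twice with one sign and once with the other.

Take a planar straight-line drawing of the incidence graph with distinct $y$-coordinates. Draw an unbounded $y$-monotone polygonal curve $C$ through the variable vertices that avoids the clause vertices and crosses the edges polynomially often.

Redraw the edges inside a small disk around each variable. Its two edges of equal sign leave to the left of $C$ and cross $C$ at the next points below and above the variable. Its third edge leaves to the right. The first two edges may be interchanged to match the cyclic order, so this is possible with a constant number of extra crossings with $C$.

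The slots are the points where $C$ meets the drawing, in their order along $C$. The curve cuts the drawing into arcs and into stars centered at clauses. Each such piece gives an item on its side, consisting of the slots at its ends. The two required conditions hold by planarity and by the local redrawing. Say that a slot *serves* the incident pieces on the side to which it is assigned.

Given a satisfying assignment, let each variable slot serve the edges of its true literal. On these edges, let each crossing slot serve the next piece toward the clause. On the other edges, let it serve the next piece toward the variable. Then all pieces are served.

Conversely, suppose that all pieces are served. Take a clause and follow the edge along which it is served back to the variable. Each arc on the way must be served at its end nearer to the variable, so the variable slot serves this edge. Since a variable slot serves edges of one sign only, this defines a satisfying assignment. ∎

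**The two-page instance.** From an instance of Slot Assignment we construct an axial scheme $J$. It has the following sequence of *levels*. For $i=0,\dots,n$ come first, if $i\ge1$, the two levels $\{p_i,p'_i\}$ and $\{q_i,q'_i\}$, and then the four levels $\{e'_i\},\{m_i\},\{m'_i\},\{e_i\}$.

Each vertex of the $\ell$-th level has a soft edge from $z_{\ell-1}$ and a soft edge to $z_\ell$. Unprimed vertices lie on the left of the axis and primed vertices on the right. We add the hard edges $(m_i,e_i)$ and $(e'_i,m'_i)$. On the left we also add:

- for each slot $i$, the hard edges $(m_{i-1},p_i)$ and $(q_i,m_i)$, and the hard *port* $f_i=(p_i,q_i)$;
- for each slot $i$, a soft path $p_i,o_i,q_i$ to the left of $f_i$;
- for consecutive slots $i<j$ of a left item with $j>i+1$, the hard edge $(m_i,m_{j-1})$;
- for each left item $X$ with first slot $i$ and last slot $j$, an *anchor* $a_X$, a soft path $o_i,a_X,o_j$, and a hard *anchor edge*. The anchor edge is $(a_X,m_j)$ if $X$ is reversed and $(m_{i-1},a_X)$ otherwise.

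We do the same on the right, with primed vertices and right items. The edges at an anchor are drawn outside the other edges of its item. Since items do not interleave, $J$ is a planar $st$-graph. Every hard edge spans a vertex of the axis, so $J$ is axial.

**Lemma 8.** The scheme $J$ has a layout with two pages if and only if the instance of Slot Assignment is positive.

*Proof.* Suppose that $J$ has such a layout. Every hard edge at $m_i$ conflicts with $(e'_i,m'_i)$, and every hard edge at $m'_i$ conflicts with $(m_i,e_i)$. So the hard edges at $m_i$ share a page $\lambda_i$, and those at $m'_i$ lie in the other page.

Consider slot $i$. Conflicts with the four edges that join its ports to $m_{i-1},m'_{i-1},m_i,m'_i$ give the following.

- If $p_i<p'_i$, then $f_i$ is in page $\lambda_{i-1}$. Otherwise $f'_i$ is not in page $\lambda_{i-1}$.
- If $q'_i<q_i$, then $f_i$ is in page $\lambda_i$. Otherwise $f'_i$ is not in page $\lambda_i$.

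If both statements concern the same port, then $\lambda_{i-1}=\lambda_i$. If they concern different ports, then $f_i$ and $f'_i$ conflict, and again $\lambda_{i-1}=\lambda_i$. We may therefore assume that all $\lambda_i$ equal $1$. For each $i$, it follows that $f_i$ is in page $1$ or $f'_i$ is in page $2$.

Assign slot $i$ to the left if $f_i$ is in page $2$, and to the right otherwise. Let $X$ be a left item. A hard path leads from its first port to its last port, using only ports of $X$ and edges of page $1$. Some edge of this path passes over $a_X$ and conflicts with the anchor edge, which is in page $1$. That edge is thus a port of $X$ in page $2$, and its slot is assigned to the left.

In the same way, a right item has a port $f'_i$ in page $1$. Then $f_i$ is in page $1$, and slot $i$ is assigned to the right.

Conversely, take a valid assignment. If slot $i$ is assigned to the left, use the order $p'_i<p_i<q_i<q'_i$ and put both ports in page $2$. Otherwise use $p_i<p'_i<q'_i<q_i$ and put both ports in page $1$. Put all other left hard edges in page $1$ and all other right hard edges in page $2$.

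For each left item $X$, choose a slot $i\in X$ assigned to the left. Place $a_X$ immediately after $o_i$ if $i$ is the first slot of $X$, and immediately before $o_i$ otherwise. Do the same on the right. All soft edges are respected.

The edges belonging to two disjoint items of one side are nested or disjoint. The anchor edges of two items that meet point away from each other. So the only conflicts within one side are between an anchor edge and the port passing over its anchor, and these lie in different pages. Finally, a port placed in the page of the opposite side passes over no endpoint of a hard edge of that side. Hence no page contains a conflict. ∎

**Theorem 3.** For every $k\ge3$, $k$UBE Testing is NP-complete for planar $st$-graphs.

*Proof.* A $k$UBE can be verified in polynomial time. Hardness follows from Lemmas 7, 8, and 6. The gadget given by Theorem 2 depends only on $k$, so the reduction runs in polynomial time. ∎

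Combining Theorem 3 with the linear-time algorithm for $k=1$ [9] and the NP-completeness of $k=2$ for planar $st$-graphs [1] gives the full classification.

**Corollary 1.** On planar $st$-graphs, and on upward planar digraphs, $k$UBE Testing is solvable in linear time for $k=1$ and is NP-complete for every $k\ge2$.

## 6 Conclusion and Open Problems

Upward planarity does not bound the page number, and testing remains NP-complete under it for every number of pages greater than one. We leave the following questions open.

- Our lower bound relies on triangles, and hence on transitive edges. It does not decide the original question of Nowakowski and Parker, whether planar posets have bounded page number.
- The maximum page number of an $n$-vertex upward planar digraph lies between $\Omega(\log^{1/3}n)$ and $O(n^{2/3}\log^{2/3}n)$. What is its order of growth?
- For $k\ge4$ our gadgets are obtained by extremal choices and are not explicit. How small can a $k$-gadget be?
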